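\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propn}{Proposition}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ab}{\bar{A}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Shapley--Folkman for moment polytopes]
      {A Shapley--Folkman theorem for moment polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moment polytope $\Delta$ of a projective variety with an action of a
reductive group is the limit of the sets $\Gamma_k/k$, where $\Gamma_k$
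consists of the highest weights in degree $k$ of the coordinate ring. We
determine the rate of this convergence. If $P$ is the weight polytope in
degree one and $d$ is the largest dimension of an orbit, we show that
$(k+d)\Delta\subset\Gamma_k+dP$ for every $k$. So the error is $O(1/k)$,
with a constant that does not involve the degree, the singularities or
the embedding dimension of the variety. The coefficient $d$ is optimal.
For a torus the statement is the Shapley--Folkman lemma.

The proof factors the coordinate ring modulo a large prime and applies
Steinberg's tensor product theorem. We give applications to orbit
closures of tensors and forms, to equations of null cones and to
occurrence obstructions. We also show that a triple of partitions with at
most $n$ rows in the Kronecker cone acquires a nonzero Kronecker
coefficient after fewer than $3n^2$ boxes are removed from each diagram.
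\end{abstract}
\maketitle

\section*{Introduction}
Let a connected complex reductive group $G$ act linearly on an
irreducible projective variety $X$ with homogeneous coordinate ring
$A=\bigoplus_kA_k$. The highest weights of $A_k$ form a finite set
$\Gamma_k$, and after scaling these sets fill out the {\it moment
polytope}:
$$\Delta=\overline{\bigcup_{k\geq1}\Gamma_k/k}\,.$$
By theorems of Mumford \cite{N} and Brion \cite{Br}, $\Delta$ is also the
dominant part of the image of the moment map. The {\it approximation
problem} asks how well $\Gamma_k/k$ approximates $\Delta$ for a given
$k$. It arises whenever one passes between the two descriptions, as in
the study of Kronecker coefficients and quantum marginals
\cite{CM,CHM}, entanglement polytopes \cite{WDGC} and scaling algorithms
\cite{B1}.

Two kinds of answer are known. The algebra of highest weight vectors is
finitely generated \cite{Gr}, so the error is at most $C(X)/k$. But the
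constant depends on the degrees of the generators, and the general bounds
of this type are exponential; see \cite{D} and \cite[\S2.3]{B1}. Even the
invariants can need exponential degree \cite{DM}. On the other hand, the
spectrum estimation theorem of Keyl and Werner \cite{KW}, used in
\cite{CM,CHM} and extended to general groups in \cite{FW}, gives
polynomial constants. But it measures fluctuations of size $\sqrt{k}$, so
its error is of order $k^{-1/2}$. We obtain the order $1/k$ with a
constant linear in $\dim G$, for every $X$. To our knowledge no bound of
order $1/k$ with a polynomial constant was known for general orbit
closures.

We explain the idea in terms of characters, using the following notation:
\begin{itemize}
\item $V(\lambda)$ = the irreducible $G$-module with highest weight $\lambda$.
\item $\chi_\lambda$ = the character of $V(\lambda)$.
\item $\chi^{(p)}=\sum c_\mu e^{p\mu}$, for a formal character $\chi=\sum c_\mu e^\mu$.
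\item $P$ = the convex hull of the weights of $A_1$.
\item $d$ = the largest dimension of a $G$-orbit in $X$.
\end{itemize}

If $G$ is a torus, then $\Delta=P$, $d=\dim P$, and $\Gamma_k$ is the set
of sums of $k$ weights of $A_1$. The Shapley--Folkman lemma \cite{Sta}
then says:
\begin{equation}\label{SF}
(k+d)\Delta\;\subset\;\Gamma_k+dP\,.
\end{equation}
Its usual proof relies on the fact that $A_k$ is spanned by products of
weight vectors of degree one. Highest weight vectors of a nonabelian
group have no such property.

Suppose now that $A$ is a polynomial ring whose variables have weights
$\omega$. For each prime $p$ its graded character factors:
$$
\prod_\omega\frac{1}{1-te^\omega}
=\Bigl(\sum_k t^{pk}(\ch A_k)^{(p)}\Bigr)\;
\prod_\omega\bigl(1+te^\omega+\cdots+t^{p-1}e^{(p-1)\omega}\bigr).
$$
The weights in the second factor have size $O(p)$, whatever $k$ is. The
first factor is built from the expressions $\chi_\nu^{(p)}$ with
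$\nu\in\Gamma_k$. These are only virtual characters in characteristic
zero, but for large $p$ they are irreducible characters in characteristic
$p$. There, Steinberg's tensor product theorem \cite{Ste} shows that every
composition factor of the product has highest weight $p\nu+O(p)$.
Dividing by $p$, we see that the scaled highest weights of large degree
stay at bounded distance from $\Gamma_k$.

For a general $X$ there is no product formula, but a surjection takes its
place. After we pass to an orbit closure and choose a Noether
normalization, only $d+1$ variables matter. The counting step is then the
pigeonhole argument from the proof of the Brian\c{c}on--Skoda theorem by
Hochster and Huneke \cite[\S5]{HH}. The outcome is that (\ref{SF}) holds
unchanged for every connected reductive group. (For other uses of
characteristic $p$ in characteristic zero multiplicity problems, see
\cite{BK}.)

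This result is Theorem \ref{t1} in \S\ref{AT}, and Theorem \ref{t2} is its
version for affine varieties. In \S\ref{GL} we specialize to general
linear groups, where it becomes a statement about removing boxes from
Young diagrams. In \S\ref{DB} we derive degree bounds, and in \S\ref{Sharp}
we show in which ways the theorem is optimal. The factorization in
characteristic $p$ is set up in \S\ref{Frob}. All proofs are in
\S\ref{Proofs}.

\section{Main results}\label{MR}
\subsection{Background on moment polytopes}\label{Bk}
Fix a maximal torus and a Borel subgroup of $G$. Let $\Lambda$ be the
weight lattice, $\Lambda^+$ the set of dominant weights, and
$\Lambda_\R=\Lambda\otimes\R$. Sums of subsets of $\Lambda_\R$ are
Minkowski sums, and $cS=\{cs:s\in S\}$.

\begin{defn}{\bf (Graded $G$-domain)}
A graded $G$-domain is a commutative graded integral domain
$A=\bigoplus_{k\geq0}A_k$ such that:
\begin{enumerate}
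\item $A_0=\C$, and $A$ is generated by the nonzero finite dimensional
space $A_1$.
\item $G$ acts rationally on $A$ by graded algebra automorphisms.
\end{enumerate}
\end{defn}

These are the homogeneous coordinate rings of the irreducible $G$-stable
closed subvarieties $X=\Proj A$ of projectivized $G$-modules. We do not
assume that $X$ is smooth or normal. We define $\Gamma_k$, $\Delta$ and
$P$ as in the Introduction, and write $\Gamma_k(X)$ and $\Delta(X)$ if
there is more than one variety. Let $d(X)$ be the largest dimension of a
$G$-orbit in $X$, so that
$$d(X)\leq\min(\dim X,\dim G).$$
All weights of $A_k$ lie in $kP$. A product of highest weight vectors is a
nonzero highest weight vector, so
$\Gamma_k+\Gamma_l\subset\Gamma_{k+l}$. Hence $\Delta$ is a compact convex
subset of $P$.

\subsection{Approximation theorems}\label{AT}

\begin{thm}\label{t1}
Let $A$ be a graded $G$-domain and let $d\geq d(X)$ be an integer. Then
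for every $k\geq0$:
$$\Gamma_k+d\Delta\;\subset\;(k+d)\Delta\;\subset\;\Gamma_k+dP\,.$$
\end{thm}

The first inclusion is just convexity. The second one gives the rate of
convergence.

\begin{propn}\label{p1}
Fix any norm on $\Lambda_\R$. For every $x\in\Delta$ and every $k\geq1$
there is $\lambda\in\Gamma_k$ with
$$\Bigl\|x-\frac{\lambda}{k}\Bigr\|\leq\frac{d(X)\diam P}{k}\,.$$
\end{propn}

Since $\Gamma_k/k$ lies in the lattice $\Lambda/k$, the order $1/k$ cannot
be improved unless $\Delta$ is a point.

There is also a statement without a grading.

\begin{thm}\label{t2}
Let $Y$ be an irreducible affine $G$-variety whose orbits have dimension at
most $d$, and let $\Gamma(Y)$ be the set of highest weights of $\C[Y]$.
Suppose that a finite dimensional submodule $V$ generates $\C[Y]$, and let
$P_0$ be the convex hull of $0$ and the weights of $V$. Then the closed
convex cone generated by $\Gamma(Y)$ is contained in $\Gamma(Y)+dP_0$.
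\end{thm}

\begin{remark}
Theorem \ref{t1} can be stated for a single vector. Let $E$ be a finite
dimensional $G$-module and $0\neq v\in E$. Let $\Gamma_k(v)$ be the set of
$\lambda$ such that $v^{\otimes k}$ has a nonzero component of type
$V(\lambda)$, and let $\Delta(v)$ be the closure of
$\bigcup_{k\geq1}\Gamma_k(v)/k$. The span of $G\cdot v^{\otimes k}$ is dual
to the degree $k$ part of the coordinate ring of
$\overline{G[v]}\subset\PP(E)$. Dualizing applies $-w_0$ to highest
weights, where $w_0$ is the longest element of the Weyl group, and weight
polytopes are stable under $w_0$. So for $d\geq\dim G[v]$ we have
\begin{equation}\label{vec}
(k+d)\Delta(v)\subset\Gamma_k(v)+dP_E\,,
\end{equation}
where $P_E$ is the convex hull of the weights of $E$.
\end{remark}

\subsection{Special cases for general linear groups}\label{GL}

\subsubsection{Tensors and forms}
Let $G=\GL_{n_1}\times\cdots\times\GL_{n_s}$, and let $E$ be a polynomial
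representation that is homogeneous of degree $m_i$ in the $i$th factor.
Highest weights are $s$-tuples of partitions. Put
$$D=\sum_{i=1}^s(n_i^2-1).$$

\begin{propn}\label{p2}
Let $0\neq v\in E$.
\begin{enumerate}
\item For every $x\in\Delta(v)$ and $k\geq0$ there is $\mu\in\Gamma_k(v)$
with $\mu\leq(k+D)x$ in every coordinate.
\item Let $\lambda$ be an $s$-tuple of partitions and let $k\geq D$,
$k\geq1$. If $N\lambda\in\Gamma_{Nk}(v)$ for some $N\geq1$, then we can
remove $m_iD$ boxes from the $i$th diagram of $\lambda$, for each $i$, so
that the result lies in $\Gamma_{k-D}(v)$.
\end{enumerate}
\end{propn}

For $E=\C^{n_1}\otimes\cdots\otimes\C^{n_s}$, the polytope $\Delta(v)$ is
the entanglement polytope of \cite{WDGC}. For $E=S^m\C^n$ the proposition
applies to the orbit closure of any form, such as a determinant or a
permanent. Note that $D$ does not depend on $v$ or on $\dim E$.

\subsubsection{Kronecker coefficients}
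For a partition $\lambda$ of $k$, let $[\lambda]$ be the corresponding
irreducible representation of the symmetric group $S_k$. The Kronecker
coefficient $g(\lambda,\mu,\nu)$ is the dimension of the space of
$S_k$-invariants in $[\lambda]\otimes[\mu]\otimes[\nu]$. We say that
$(\lambda,\mu,\nu)$ lies in the {\it Kronecker cone} if
$g(N\lambda,N\mu,N\nu)>0$ for some $N\geq1$. Many triples in the cone have
coefficient zero, and deciding positivity is NP-hard \cite{IMW}. However,
the failure of saturation is confined to a bounded number of letters.

\begin{propn}\label{p3}
Let $\lambda,\mu,\nu$ be partitions of $k$ with at most $n$ rows, and
suppose that $(\lambda,\mu,\nu)$ lies in the Kronecker cone. Let
$D=3(n^2-1)\leq k$. Then there are partitions $\lambda'\subset\lambda$,
$\mu'\subset\mu$, $\nu'\subset\nu$ of $k-D$ with
$g(\lambda',\mu',\nu')>0$. Equivalently,
$[\lambda]\otimes[\mu]\otimes[\nu]$ contains a nonzero vector fixed by
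$S_{k-D}$.
\end{propn}

\subsection{Degree bounds}\label{DB}
In this subsection we use a Euclidean norm on $\Lambda_\R$ that is
invariant under the Weyl group.

\subsubsection{Equations of null cones}
Let $E$ be a finite dimensional $G$-module whose weights have norm at most
$L$. Its {\it weight margin} $\gamma$ is the least distance from $0$ to a
convex hull of weights of $E$ that does not contain $0$; see \cite{B2}. We
assume that $E$ has a nonzero weight, so that $\gamma$ is defined.

\begin{propn}\label{p4}
Let $d=\dim G$ and $k>dL/\gamma$. Then the null cone of $E$ is the common
zero set of those isotypic components of $S^k(E^*)$ whose highest weight
has norm at most $dL$.
\end{propn}

\subsubsection{Occurrence obstructions}
Let $X$ and $X'$ be irreducible $G$-stable closed subvarieties of
$\PP(V^*)$. An element of $\Gamma_k(X')\setminus\Gamma_k(X)$ is called an
{\it occurrence obstruction}, since it proves that $X'\not\subset X$; see
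\cite{MS}. Let $P_V$ be the convex hull of the weights of $V$, and let
$d=\max(d(X),d(X'))$.

\begin{propn}\label{p5}
\mbox{}
\begin{enumerate}
\item If some point of $\Delta(X')$ has distance $\varepsilon>0$ from
$\Delta(X)$, then there is an occurrence obstruction in every degree
$k>d\diam(P_V)/\varepsilon$.
\item If $\Delta(X')\subset\Delta(X)$, then
$\Gamma_{k+d}(X')\subset\Gamma_k(X)+dP_V$ for every $k\geq0$.
\end{enumerate}
\end{propn}

Thus, when the polytopes give no obstruction, every occurrence obstruction
of degree at least $d$ lies within $dP_V$ of a weight that does occur
for $X$.

\subsection{Sharpness}\label{Sharp}

\begin{propn}\label{p6}
\mbox{}
\begin{enumerate}
\item For every $d\geq1$ there is a graded $G$-domain with $d(X)=d$ such
that $(k+d-1)\Delta\not\subset\Gamma_k+(d-1)P$ for all $k\geq1$.
\item In Theorem \ref{t1} we cannot replace $P$ by $\Delta$, however large
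$d$ is.
\item If the conclusion of Proposition \ref{p3} holds for a given $n$ with
an integer $D\geq0$ in place of $3(n^2-1)$, then $D\geq w(n-w^2)$ for all
$w\geq1$. In particular
$$D\geq\Bigl(\frac{2}{\sqrt{27}}-o(1)\Bigr)n^{3/2},$$
and in Theorem \ref{t1} we cannot replace $d(X)$ by a constant multiple of
the rank of $G$.
\end{enumerate}
\end{propn}

\begin{remark}
So the best constant in Proposition \ref{p3} has order between $n^{3/2}$
and $n^2$. We do not determine it.
\end{remark}

\section{Frobenius factorization of graded $G$-domains}\label{Frob}
Replacing $G$ by a finite central cover does not change $\Gamma_k$,
$\Delta$, $P$ or the orbits. So in this section, and in the proof of
Theorem \ref{t1}, we assume that $G$ is the product of a torus and a simply
connected semisimple group. Let $\alpha_i$ be the simple roots,
$\varpi_i\in\Lambda^+$ the fundamental weights, and $\rho=\sum_i\varpi_i$.

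\subsection{Characters in characteristic $p$}\label{Charp}
Let $G_\Z$ be the split form of $G$ over $\Z$. For a prime $p$, let $\F$ be
an algebraic closure of $\F_p$ and let $G_\F$ be the corresponding group.
All $G_\F$-modules below are rational. Let $L(\lambda)$ be the simple
$G_\F$-module with highest weight $\lambda\in\Lambda^+$, and put
$\ell_\lambda=\ch L(\lambda)$. We use three standard facts.
\begin{itemize}
\item[(F1)] The $\ell_\lambda$ are linearly independent, so the character
of a finite dimensional module determines its composition factors. The
character $\chi_\lambda$ is that of a $G_\F$-module having $L(\lambda)$ as
a composition factor \cite[II.2, II.5.11]{J}.
\item[(F2)] If $\langle\lambda+\rho,\alpha^\vee\rangle\leq p$ for all
positive roots $\alpha$, then $\ell_\lambda=\chi_\lambda$
\cite[II.5.6]{J}.
\item[(F3)] (Steinberg's tensor product theorem.) If
$0\leq\langle\eta,\alpha_i^\vee\rangle<p$ for all $i$ and
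$\kappa\in\Lambda^+$, then
$\ell_{\eta+p\kappa}=\ell_\eta\,\ell_\kappa^{(p)}$
\cite{Ste}, \cite[II.3.16]{J}.
\end{itemize}

For a finite dimensional $G_\F$-module $E$, let $E^{[p]}\subset S^pE$ be
the span of the $p$th powers of the elements of $E$. It is a submodule. The
$p$th powers of a basis of $E$ form a basis of $E^{[p]}$, so
$$\ch E^{[p]}=(\ch E)^{(p)}.$$
The next lemma is the point where the group is made to behave like a
torus.

\begin{lemma}\label{l1}
Let $\Gamma\subset\Lambda^+$ be finite and let $C>0$. For all sufficiently
large primes $p$ the following holds. Let $E$ and $M$ be finite dimensional
$G_\F$-modules such that:
\begin{enumerate}
\item $\ch E$ is a sum of characters $\chi_\nu$ with $\nu\in\Gamma$.
\item $\langle\eta,\alpha_i^\vee\rangle\leq Cp$ for all weights $\eta$ of
$M$ and all $i$.
\end{enumerate}
Then the highest weight of each composition factor of $E^{[p]}\otimes M$
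has the form $p\nu+\omega$, where $\nu\in\Gamma$ and $\omega$ is a weight of
$M$.
\end{lemma}

\subsection{Reduction of the coordinate ring}\label{Red}
We need models of $A$ in characteristic $p$ in which one degree bound
holds uniformly in $p$.

\begin{lemma}\label{l2}
Let $A$ be a graded $G$-domain with $\dim X=d$. There is an integer
$r\geq0$ such that for infinitely many primes $p$ we can find a
commutative graded $\F$-algebra $\Ab$, a rational action of $G_\F$ on $\Ab$
by graded algebra automorphisms, and elements $y_0,\ldots,y_d\in\Ab_1$
satisfying:
\begin{enumerate}
\item $\ch\Ab_j=\ch A_j$ for all $j\geq0$.
\item $\Ab_{j+1}=y_0\Ab_j+\cdots+y_d\Ab_j$ for all $j\geq r$.
\end{enumerate}
\end{lemma}

The elements $y_i$ need not span a submodule. They serve only to prove
that the following equivariant map is onto. This map replaces the product
formula of the Introduction.

\begin{lemma}\label{l3}
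Let $\Ab$ be as in Lemma \ref{l2}. If $k\geq0$ and $j\geq p(k+d)+r$, then
multiplication is a surjection of $G_\F$-modules:
$$(\Ab_k)^{[p]}\otimes\Ab_{j-pk}\longrightarrow\Ab_j\,.$$
\end{lemma}

\section{Proofs}\label{Proofs}
\subsection{Proof of Lemmas \ref{l1}-\ref{l3}}

\begin{proof}[Proof of Lemma \ref{l1}]
The character of $E^{[p]}\otimes M$ is a sum of terms
$\chi_\nu^{(p)}\ell_\eta$, where $\nu\in\Gamma$ and $L(\eta)$ is a
composition factor of $M$. Fix one such term and write
$$\eta=\eta_0+p\eta_1,\qquad
\eta_1=\sum_i\bigl\lfloor\langle\eta,\alpha_i^\vee\rangle/p\bigr\rfloor\,\varpi_i\,.$$
Then $0\leq\langle\eta_0,\alpha_i^\vee\rangle<p$ for all $i$. By (2),
$\eta_1$ belongs to the finite set
$$H=\Bigl\{\sum_ic_i\varpi_i: c_i\in\Z,\ 0\leq c_i\leq C\Bigr\},$$
which does not depend on $p$. In characteristic zero we decompose:
$$\chi_\nu\chi_{\eta_1}=\sum_\kappa c^\kappa_{\nu\eta_1}\chi_\kappa\,,
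\qquad c^\kappa_{\nu\eta_1}\geq0.$$
As $(\nu,\eta_1)$ runs over $\Gamma\times H$, only finitely many $\kappa$
occur. Take $p$ so large that (F2) applies to all these $\kappa$ and to all
elements of $H$. By (F3),
\begin{equation}\label{eta}
\ell_\eta=\ell_{\eta_0}\,\chi_{\eta_1}^{(p)}.
\end{equation}
The operation $\chi\mapsto\chi^{(p)}$ is a ring homomorphism. So a second
application of (F3) gives:
$$\chi_\nu^{(p)}\ell_\eta
=\ell_{\eta_0}\,(\chi_\nu\chi_{\eta_1})^{(p)}
=\sum_\kappa c^\kappa_{\nu\eta_1}\,\ell_{\eta_0}\,\ell_\kappa^{(p)}
=\sum_\kappa c^\kappa_{\nu\eta_1}\,\ell_{\eta_0+p\kappa}\,.$$
By (F1), every composition factor of $E^{[p]}\otimes M$ is therefore of the
form $L(\eta_0+p\kappa)$ with $V(\kappa)\subset V(\nu)\otimes V(\eta_1)$.

The highest weight of a constituent of $V(\nu)\otimes V(\eta_1)$ is
$\nu+\beta$ for some weight $\beta$ of $V(\eta_1)$. Thus
$$\eta_0+p\kappa=p\nu+(\eta_0+p\beta).$$
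Both factors in (\ref{eta}) have nonnegative coefficients. Hence
$\eta_0+p\beta$ is a weight of $L(\eta)$, and so of $M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
Put $V=A_1$ and write $A=S(V)/I$. Choose a $G_\Z$-stable lattice
$V_\Z\subset V$, for example a direct sum of integral Weyl modules
\cite[II.8]{J}, and fix a basis of it. The ring $A$ has Krull dimension
$d+1$. By Noether normalization there are $y_0,\ldots,y_d\in V$ such that
$A/(y_0,\ldots,y_d)$ is finite dimensional. So for some $r\geq0$, each of
the finitely many monomials $m$ of degree $r+1$ in the basis satisfies
\begin{equation}\label{rel}
m\equiv\sum_iy_i\,a_{m,i}\pmod I,\qquad a_{m,i}\in S^r(V).
\end{equation}

Let $R\subset\C$ be a finitely generated subring that contains the
coefficients of the $y_i$, of the $a_{m,i}$, and of a finite set of
homogeneous generators of $I$. Put
$$V_R=V_\Z\otimes R,\qquad I_R=I\cap S(V_R),\qquad A_R=S(V_R)/I_R\,.$$
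Since $I_R$ generates $I$, we have $A_R\otimes_R\C=A$.

The coaction $S(V_R)\to S(V_R)\otimes_\Z\Z[G]$ sends $I_R$ into the kernel
of the map $S(V_R)\otimes_\Z\Z[G]\to A\otimes_\Z\Z[G]$, because $I$ is
$G$-stable. Since $\Z[G]$ is flat over $\Z$, this kernel is
$I_R\otimes_\Z\Z[G]$. Hence $G_R$ acts on $A_R$ by graded algebra
automorphisms.

By generic freeness \cite[Theorem 14.4]{E}, after inverting one nonzero
element of $R$ we may assume that $A_R$ is a free $R$-module. Each weight
space in each degree is a finitely generated direct summand of $A_R$. It is
therefore projective, and its rank is the dimension of the corresponding
weight space of $A$.

Since $R$ is a finitely generated domain of characteristic zero, there is a
homomorphism $R\to\F$ for all but finitely many $p$. Put
$\Ab=A_R\otimes_R\F$. Then (1) holds by the previous paragraph. The
relations (\ref{rel}) hold in $A_R$, which gives (2) for $j=r$. As $\Ab$ is
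generated in degree one, (2) follows for all $j\geq r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l3}]
The map is induced by the multiplication $S^p(\Ab_k)\to\Ab_{pk}$, so it is
equivariant. By Lemma \ref{l2}(2), $\Ab_j$ is spanned by the elements
$y^{\mathbf a}b$, where $b\in\Ab_r$ and $y^{\mathbf a}$ is a monomial in
$y_0,\ldots,y_d$ of degree $|\mathbf a|=j-r\geq p(k+d)$. Write
$\mathbf a=p\mathbf q+\mathbf s$ with $0\leq s_i<p$. There are $d+1$
exponents, so $|\mathbf s|<p(d+1)$ and
$$|\mathbf q|>(k+d)-(d+1)=k-1.$$
Hence $y^{\mathbf q}$ is divisible by a monomial $u$ of degree $k$. Then
$y^{\mathbf a}b\in u^p\Ab_{j-pk}$, which lies in the image.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
For $k=0$ the theorem says that $d\Delta\subset dP$, which is clear. Let
$k\geq1$. The first inclusion holds because $\Gamma_k\subset k\Delta$ and
$\Delta$ is convex.

The set $\Gamma_k+dP$ is compact. So for the second inclusion it is enough
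to prove
\begin{equation}\label{goal}
(k+d)x\in\Gamma_k+dP
\end{equation}
when $x=\mu/N$ with $N\geq1$ and $\mu\in\Gamma_N$. Let $f\in A_N$ be a
highest weight vector of weight $\mu$.

{\it Step 1: reduction to $d=\dim X$.} Choose $z\in X$ with $f(z)\neq0$. The
orbit closure $X'=\overline{Gz}$ is irreducible, of dimension $d'\leq d$.
Its coordinate ring $A'$ is a graded $G$-domain and a quotient of $A$. The
image of $f$ in $A'$ is nonzero, so $\mu\in\Gamma_N(X')$. By complete
reducibility $\Gamma_k(X')\subset\Gamma_k$, and the weight polytope of
$A'_1$ is contained in $P$. If (\ref{goal}) holds for $A'$ and $d'$, then,
since $x\in P$ and $P$ is convex,
$$(k+d)x=(k+d')x+(d-d')x\in\Gamma_k+d'P+(d-d')P=\Gamma_k+dP.$$
So we may assume that $d=\dim X$.

{\it Step 2: a composition factor in large degree.} Let $r$, $p$ and $\Ab$
be as in Lemma \ref{l2}. Let $j$ be the least multiple of $N$ with
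$j\geq p(k+d)+r$. Then
$$j=p(k+d)+c_p\,,\qquad 0\leq c_p<r+N.$$
The power $f^{j/N}$ is nonzero, so $jx\in\Gamma_j$. By Lemma \ref{l2}(1),
$\ch\Ab_j$ is a sum of characters $\chi_\lambda$, one of which is
$\chi_{jx}$. By (F1), $L(jx)$ is a composition factor of $\Ab_j$. By Lemma
\ref{l3}, it is also a composition factor of
$$(\Ab_k)^{[p]}\otimes\Ab_{pd+c_p}\,.$$

{\it Step 3: passing to the limit.} We apply Lemma \ref{l1} with
$\Gamma=\Gamma_k$, $E=\Ab_k$ and $M=\Ab_{pd+c_p}$. Its first hypothesis
holds by Lemma \ref{l2}(1). For the same reason the weights of $M$ lie in
$(pd+c_p)P$, so its second hypothesis holds with a constant $C$ that does
not depend on $p$. Thus for infinitely many $p$ there are
$\nu_p\in\Gamma_k$ and $\xi_p\in P$ with
$$\bigl(p(k+d)+c_p\bigr)x=p\nu_p+(pd+c_p)\xi_p\,.$$
Dividing by $p$, we obtain:
$$(k+d)x=\nu_p+d\xi_p+\frac{c_p}{p}(\xi_p-x).$$
The last term tends to zero as $p\to\infty$. Since $\Gamma_k+dP$ is closed,
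(\ref{goal}) follows. \qed

\subsection{Proof of Theorem \ref{t2}}
Consider the graded $G$-domain
$$A=\bigoplus_{k\geq0}(\C+V)^k\,t^k\;\subset\;\C[Y][t].$$
The variety $X=\Proj A$ contains $Y$ as the dense open set $t\neq0$. The
largest orbit dimension is attained on a dense open subset of $X$, so
$d(X)\leq d$. Moreover $P=P_0$ and $0\in\Delta$, and the sets $\Gamma_k$
increase to $\Gamma(Y)$.

Let $x$ be a nonnegative real combination of finitely many elements of
$\Gamma(Y)$. Since $\Delta$ is convex and contains $0$, we have
$x\in(k+d)\Delta$ for large $k$. By Theorem \ref{t1},
$x\in\Gamma(Y)+dP_0$. This set is closed, being the sum of a subset of a
lattice and a compact set. \qed

\subsection{Proof of Propositions \ref{p1}-\ref{p3}}
\subsubsection{Proof of Proposition \ref{p1}}
Let $d=d(X)$. Theorem \ref{t1} gives $\lambda\in\Gamma_k$ and $\xi\in P$
with $(k+d)x=\lambda+d\xi$. Then $kx-\lambda=d(\xi-x)$, and both $x$ and
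$\xi$ lie in $P$. \qed

\subsubsection{Proof of Proposition \ref{p2}}
The center of $G$ acts on $E$ by scalars, so every orbit in $\PP(E)$ has
dimension at most $D$. The weights of $E$ have nonnegative coordinates,
hence so does every point of $P_E$. Now (1) follows from (\ref{vec}).

For (2), we have $\lambda/k\in\Delta(v)$. By (1) in degree $k-D$, there is
$\mu\in\Gamma_{k-D}(v)$ with $\mu\leq\lambda$ in every coordinate. The
$i$th diagrams of $\lambda$ and $\mu$ have $m_ik$ and $m_i(k-D)$ boxes
respectively. \qed

\subsubsection{Proof of Proposition \ref{p3}}
We may assume $k\geq1$. Let $G=\GL_n^3$ and
$A=S(\C^n\otimes\C^n\otimes\C^n)$. By Schur--Weyl duality, $\Gamma_k$
consists of the triples of partitions of $k$ with at most $n$ rows whose
Kronecker coefficient is nonzero. The hypothesis gives
$(\lambda,\mu,\nu)\in k\Delta$, and $d(X)\leq D$ because the center acts by
scalars. By Theorem \ref{t1},
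$$(\lambda,\mu,\nu)\in\Gamma_{k-D}+DP.$$
The points of $P$ have nonnegative coordinates, which proves the first
statement. By the branching rule, the constituents of the restriction of
$[\lambda]$ to $S_{k-D}$ are exactly the $[\lambda']$ with
$\lambda'\subset\lambda$ of size $k-D$. So the two statements are
equivalent. \qed

\subsection{Proof of Propositions \ref{p4}-\ref{p5}}
\subsubsection{Proof of Proposition \ref{p4}}
Let $U\subset S^k(E^*)$ be the sum of the given isotypic components. Its
zero set is $G$-stable and contains $0$.

Suppose that $v$ is not in the null cone. Some homogeneous invariant of
positive degree is nonzero at $v$, so $0\in\Delta(X)$ for
$X=\overline{G[v]}\subset\PP(E)$. By Theorem \ref{t1} there is
$\lambda\in\Gamma_k(X)$ with $-\lambda\in dP$. Hence $\|\lambda\|\leq dL$.
So $U$ does not vanish on $X$, and being $G$-stable it does not vanish at
$v$.

Now let $v\neq0$ be in the null cone. By the Hilbert--Mumford criterion we
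may replace $v$ by a translate whose set of weights $\Sigma$ has a convex
hull not containing $0$. Every sum of $k$ elements of $\Sigma$ then has
norm at least $k\gamma>dL$. A polynomial of degree $k$ and weight $\omega$
can be nonzero at $v$ only if $-\omega$ is such a sum. All weights of $U$
have norm at most $dL$, so $U$ vanishes at $v$. \qed

\subsubsection{Proof of Proposition \ref{p5}}
The weight polytopes of $X$ and $X'$ in degree one are contained in $P_V$.
For (1), let $x\in\Delta(X')$ be the given point. Proposition \ref{p1}
provides $\lambda\in\Gamma_k(X')$ with $\|x-\lambda/k\|<\varepsilon$. Then
$\lambda/k\notin\Delta(X)$, so $\lambda\notin\Gamma_k(X)$. For (2), Theorem
\ref{t1} gives:
$$\Gamma_{k+d}(X')\subset(k+d)\Delta(X')\subset(k+d)\Delta(X)
\subset\Gamma_k(X)+dP_V\,.$$
\qed

\subsection{Proof of Proposition \ref{p6}}
\begin{proof}[Proof of (1)]
Let $G=(\C^*)^{d+1}$ act on $A=\C[z_0,\ldots,z_d]$, where $z_i$ has weight
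$e_i$. Then $d(X)=d$, and $\Delta=P$ is the standard simplex. The point
$$x=(k-1)e_0+\frac{d}{d+1}(e_0+\cdots+e_d)$$
lies in $(k+d-1)\Delta$. An integer vector that is at most $x$ in every
coordinate has coordinate sum at most $k-1$. So $x\notin\Gamma_k+(d-1)P$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $G=\SL_2$ and $A=S(V(2))$. Then $\Gamma_1=\{2\}$, while the quadratic
invariant gives $\Delta=[0,2]$. The point $0$ lies in $(1+d)\Delta$ but not
in $\Gamma_1+d\Delta$.
\end{proof}

\begin{proof}[Proof of (3)]
We adapt the known lower bound for the degree of an invariant of tensors;
see \cite{BI}. Let $\lambda=\mu=\nu=(w^n)$ be the rectangle with $n$ rows
and $w$ columns, and let $k=nw$.

The tensor $\sum_ie_i\otimes e_i\otimes e_i$ has scalar marginals, so it is
semistable for $\SL_n^3$ by \cite{KN}. Hence there is a nonzero homogeneous
$\SL_n^3$-invariant of positive degree. Its weight for $\GL_n^3$ is
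$((N^n),(N^n),(N^n))$ for some $N\geq1$. Its $w$th power shows that
$g(N\lambda,N\mu,N\nu)>0$. So our triple lies in the Kronecker cone.

If $D>k$, the inequality in (3) is clear. Otherwise there are subdiagrams
$\lambda',\mu',\nu'$ of size $k-D$ with $g(\lambda',\mu',\nu')>0$. Their
transposes have at most $w$ rows. Transposing a diagram tensors the
representation of the symmetric group with the sign character. So, by
Schur--Weyl duality, $g(\lambda',\mu',\nu')$ is the multiplicity in
$$\textstyle\bigwedge^{k-D}(\C^w\otimes\C^w\otimes\C^w)$$
of the irreducible $\GL_w^3$-module labelled by the three transposes. This
exterior power is thus nonzero, and $k-D\leq w^3$. That is,
$D\geq w(n-w^2)$.

Taking $w=\lfloor\sqrt{n/3}\rfloor$ gives the asymptotic bound. Finally,
$\GL_n^3$ has rank $3n$. If Theorem \ref{t1} held with a constant multiple
of the rank in place of $d(X)$, the proof of Proposition \ref{p3} would
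give $D=O(n)$, which is impossible.
\end{proof}

\end{document}
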